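\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\title{Small gaps between primes with a given primitive root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{apc}{Artin's conjecture}
\numberwithin{equation}{section}

\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Dd{\mathcal{D}}
\newcommand\Ss{\mathcal{S}}
\newcommand\e{\mathbf{e}}
\newcommand\Nm{\mathrm{N}}
\newcommand\fa{\mathfrak{a}}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
Let $g\neq-1$ be a nonsquare integer, and let $q_1<q_2<\dots$ be the primes with primitive root $g$. Pollack deduced from the Generalized Riemann Hypothesis (GRH) that $\liminf(q_{n+m-1}-q_n)\le C_m$, with $C_m$ independent of $g$ but triply exponential in $m$. Under the same hypothesis, we show that one can take $C_2=6720$ and $C_m\ll e^{3.8075m}$. The latter is the best published bound for the sequence of all primes. With no hypothesis, we prove: \emph{For all but finitely many squarefree $g$, we have $\liminf(q_{n+1}-q_n)\le246$.} The primes produced are consecutive. We also show that constants valid for every $g$ must satisfy $C_2\ge30$ and $C_m\gg m(\log m)^2$, and that these bounds are sharp if Dickson's conjecture holds.
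\end{abstract}

\maketitle

\section{Introduction}

The primes studied here are the subject of a prediction made in 1927.

\begin{apc}
Every nonsquare integer $g\ne-1$ is a primitive root for a set of primes of positive relative density.
\end{apc}

Hooley \cite{hooley} derived this from GRH for Dedekind zeta functions. Gupta and Murty \cite{GM} and Heath-Brown \cite{HB} showed unconditionally that the set is infinite for most $g$, and a recent preprint \cite{OAI} does so for every $g$.

Write $q_1<q_2<\dots$ for the primes with primitive root $g$. Using the sieve of Maynard \cite{maynard} and Tao, Pollack \cite{pollack} proved on GRH that
\begin{equation}\label{eq:goal}
\liminf_{n\to\infty}\,(q_{n+m-1}-q_n)\le C_m,
\end{equation}
with $C_m$ independent of $g$. His argument gives $C_m=(k-1)\cdot(9k^24^k)!$, where $k$ is roughly $e^{4m}$. Already $C_2$ exceeds $10^{10^{35}}$. For the sequence of all primes, by contrast, Polymath \cite{P8b} obtained $246$ when $m=2$, and Stadlmann \cite{stadlmann} obtained $O(e^{3.8075m})$ in general. Our main theorem shows that Stadlmann's bound survives when a primitive root is prescribed.

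\begin{thm}[conditional on GRH]\label{thm:main}
There are constants $C_m$, independent of $g$, with
\[ C_2=6720\qquad\text{and}\qquad C_m\ll e^{3.8075m}, \]
such that the following holds for every nonsquare $g\ne-1$ and every $m\ge2$. Infinitely many runs of $m$ consecutive primes, all with primitive root $g$, have diameter at most $C_m$. In particular, \eqref{eq:goal} holds.
\end{thm}

Proofs of GRH for all Dedekind zeta functions have very recently been announced; see \cite[Theorem 1.1]{ERH}. Granting that result, both Pollack's theorem and Theorem \ref{thm:main} are unconditional. We have not verified it, and so we keep the hypothesis visible. It enters only through Lemma \ref{lem:hooley}. Our second theorem does not use it at all.

\begin{thm}\label{thm:246}
For each $m\ge2$ there is a number $P_m$ with the following property. If some prime larger than $P_m$ divides $g$ exactly once, then the conclusion of Theorem \ref{thm:main} holds unconditionally for $g$ and $m$, and when $m=2$ it holds with $246$ in place of $6720$.
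\end{thm}

Thus $\liminf(q_{n+1}-q_n)\le246$ for all but finitely many squarefree $g$, and for all but $O(\sqrt X)$ integers $|g|\le X$. In the final section we bound from below any constants valid for all $g$, and we show on Dickson's conjecture that the best value of $C_2$ is $30$ (Theorem \ref{thm:optimal}).

The closest earlier work after \cite{pollack} is that of Baker and Pollack \cite{BP}. Given a suitable set of $\exp(Cm)$ bases, they unconditionally find $m$ consecutive primes, each having \emph{some} member of the set as a primitive root, in an interval of length $\mathfrak f\exp(C'm)$. Here $\mathfrak f$ is a conductor depending on the bases. We borrow from them the plan of sieving $p$ and $p-1$ together, which goes back to Pintz \cite{pintz} and to Li and Pan \cite{LP}. Local obstructions for pairs of primes with a given primitive root are studied in \cite{TWZ}.

Three further ingredients are needed. The first is a narrow tuple adapted to $g$. The second is a version of Stadlmann's equidistribution theorem for moduli divisible by $8$; for example, $g=2$ forces $p\equiv\pm3\pmod 8$, while her moduli are squarefree. The third, used to reach $246$, is a mean square estimate over bases that lets $p-1$ have small odd prime factors.

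\subsection*{Notation}
We reserve $p,q,\ell$ for primes, and $x$ is large. We write $\e(t)=e^{2\pi it}$, $\tau$ for the divisor function, $*$ for Dirichlet convolution, and $\bar n$ for the inverse of $n$ to the modulus at hand.

\section{Technical preparation}

\subsection{Primes of large index}
Say that $q$ \emph{obstructs} $g$ at $p$ if $q\mid p-1$ and $g^{(p-1)/q}\equiv1\pmod p$. For $p\nmid g$, the integer $g$ is a primitive root exactly when no prime obstructs it. The next two lemmas are from \cite{hooley} and \cite{MS}, respectively; for the second, see also \cite[Lemma 2.1]{BP}.

\begin{lem}[conditional on GRH]\label{lem:hooley}
Fix a nonsquare $g\ne-1$. A prime $q\le X$ obstructs $g$ at $O_g(X/q^2+X^{1/2}\log X)$ primes $p\le X$.
\end{lem}

\begin{lem}\label{lem:MS}
Fix $t$ multiplicatively independent integers. The number of primes modulo which they generate a group of order at most $Y$ is $O(Y^{1+1/t})$.
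\end{lem}

\subsection{Multiplicative functions}
We use the following case of a theorem of Nair \cite{nair}.

\begin{lem}\label{lem:nair}
Let $P\in\Z[T]$ have nonzero discriminant and no fixed prime divisor, and let $\omega_P(q)$ count its roots modulo $q$. If $f$ is multiplicative and $0\le f\le\tau^B$, then
\[ \sum_{n\le X,\ P(n)\neq0}f(|P(n)|)\ll_{P,B}X\exp\bigg(\sum_{q\le X}\frac{(f(q)-1)\,\omega_P(q)}q\bigg). \]
\end{lem}

\subsection{Convolutions in progressions}\label{sec:conv}
Put $\theta_0=0.5253$, and let $\delta>0$ be a sufficiently small absolute constant. Let $\Dd$ be the set of odd squarefree $d\le x^{\theta_0}$ whose prime factors are all below $x^\delta$. Set
\[ \Delta(f;d,a)=\sum_{n\equiv a\ (d)}f(n)-\frac1{\phi(d)}\sum_{(n,d)=1}f(n). \]
We call $f$ \emph{well distributed} if $\sum_{d\in\Dd}|\Delta(f;d,a)|\ll_Ax(\log x)^{-A}$ for every $A$, uniformly for $a$ coprime to all $d\in\Dd$.

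A \emph{sequence at scale $N$} is a real sequence supported on $n\asymp N$ and of size $O((\tau(n)\log x)^{O(1)})$. It is \emph{smooth} if it equals $\psi_0(n/N)$, where $\psi_0$ is supported in a fixed compact subset of $(0,\infty)$ and $\psi_0^{(j)}\ll_j(\log x)^{O_j(1)}$ for all $j$. A sequence $\beta$ at scale $N$ is \emph{Siegel--Walfisz} if
\[ \Delta(\beta\,1_{(\cdot,r)=1};d,a)\ll_A\tau(dr)^{O(1)}N(\log x)^{-A}\qquad\text{for all $d,r,A$ and $(a,d)=1$.} \]
The following is \cite[Proposition 1]{stadlmann} with $\omega=0.01265$ and $\sigma=0.095$. Its hypotheses, that $72\omega+24\delta$, $48\omega+16\delta+4\sigma$ and $64\omega+20\delta+2\sigma$ are below $1$, hold for small $\delta$.

\begin{thm}\label{thm:typeII}
Let $\alpha,\beta$ be sequences at scales $x/N$ and $N$, where $x^{0.405}\le N\le x^{1/2}$. If $\beta$ is Siegel--Walfisz, then $\alpha*\beta$ is well distributed.
\end{thm}

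We also need some exponential sums. Weil's bound gives, for an interval $I$,
\begin{equation}\label{eq:weil}
\sum_{n\in I,\ (n,c)=1}\e(u\bar n/c)\ll_\epsilon c^{\epsilon}\big(c^{1/2}+|I|\,(u,c)/c\big).
\end{equation}
For $(t,d)=1$ put $K(t;d)=d^{-1}\sum_{u_1u_2u_3\equiv t\ (d)}\e((u_1+u_2+u_3)/d)$, and put $K(t;d)=0$ otherwise. Then $K(t;d_1d_2)=K(t\bar d_2^{\,3};d_1)K(t\bar d_1^{\,3};d_2)$ for coprime $d_1,d_2$. By work of Deligne and Katz (see \cite[\S6]{P8a}), we have $|K(t;p)|\le3$ and, for $p\nmid uu'$,
\begin{equation}\label{eq:deligne}
\begin{split}
\sum_{t\bmod p}K(ut;p)\,\e(vt/p)&\ll p^{1/2},\\
\sum_{t\bmod p}K(ut;p)\overline{K(u't;p)}\,\e(vt/p)&\ll p^{1/2}(u-u',v,p)^{1/2}.
\end{split}
\end{equation}

\subsection{Sums of Hecke characters}
The next lemma is used only for the constant $246$. Part (ii) follows the method of Jutila \cite{jutila} and Harcos \cite{harcos}. We give the proof because we need the dependence on $d$.

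\begin{lem}\label{lem:hecke}
Let $\xi$ be a ray class character of $\Q(\zeta_v)$. Suppose that no Dirichlet character $\chi$ satisfies $\xi=\chi\circ\Nm$ at all but finitely many primes. Put $a_\xi(n)=\sum_{\Nm\fa=n}\xi(\fa)$. Uniformly over all residue classes $a\bmod d$:
\begin{enumerate}
\item[(i)] $\sum_{n\equiv a\ (d)}a_\xi(n)e^{-n/x}\ll_\xi d^{O_v(1)}x^{1/2}$;
\item[(ii)] if $v=3$ and $h\ge1$, then $\sum_{n\equiv a\ (d)}\overline{a_\xi(n)}\,a_\xi(n+h)e^{-n/x}\ll_{\xi,h}d^2x^{0.91}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $\fa=\mathfrak{bc}$, where $\mathfrak b$ is composed of primes dividing $d$ and $\mathfrak c$ is coprime to $d$. Given $\mathfrak b$, the congruence is detected by a combination of the $\chi(\Nm\mathfrak c)$, $\chi\bmod d$, with coefficients of size at most $1$. Each function $\sum_{\mathfrak c}\xi(\mathfrak c)\chi(\Nm\mathfrak c)\Nm\mathfrak c^{-s}$ is entire. By convexity, it is $\ll_\xi(d|s|)^{O_v(1)}$ on $\Re s=\frac12$. Mellin inversion therefore bounds the sum on $\mathfrak c$ by $O_\xi(d^{O_v(1)}(x/\Nm\mathfrak b)^{1/2})$. Finally, $\sum_{\mathfrak b}\Nm\mathfrak b^{-1/2}\le d^{2\phi(v)}$.

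(ii) We may assume $d\le x^{1/20}$. By Hecke's theorem \cite[Theorem 4.8.2]{miyake}, $f(z)=\sum a_\xi(n)\e(nz)$ is a cusp form of weight $1$, with some level $N$ and character $\psi$. Put $y=1/(4\pi x)$. After detecting the congruence with additive characters, it suffices to bound
\[ \int_0^1\overline{f(u+t/d+iy)}\,f(u+iy)\,\e(-hu)\,du\qquad(t\in\Z). \]
The integrand is $O(x)$, since $f(z)\ll(\Im z)^{-1/2}$.

Let $C=x^{3/5}$, let $c$ run over the multiples of $Nd^2$ in $[C,2C]$, and put $L=\sum_c\phi(c)\gg C^{2-\epsilon}d^{-2}$. Let $I(u)$ be $(2yL)^{-1}$ times the number of reduced fractions $b/c$ within $y$ of $u$. Jutila's lemma \cite{jutila}, valid for $C^{-2}\le y\le C^{-1}$, states that $\int_0^1|1-I|^2\ll C^{2+\epsilon}/(yL^2)$. So inserting $I(u)$ changes our integral by $O(d^2x^{0.9+\epsilon})$.

Now write $u+iy=b/c+w$, where $|\Re w|\le y$. By modularity,
\[ f(b/c+w)=-\psi(\bar b)(cw)^{-1}f\big(-\bar b/c-1/(c^2w)\big). \]
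The same holds with $b$ replaced by $b+tc/d$. This number is congruent to $b$ modulo $N$, and its inverse modulo $c$ is $\bar b-\bar b^2tc/d$, because $d^2\mid c$. We have $|cw|^{-2}\ll x^{4/5}$ and $\Im(-1/(c^2w))\gg x^{-1/5}$. Hence the absolute values of the terms in each of the two new Fourier series sum to $O(x^{1/5+\epsilon})$. For a pair of terms $n_1,n_2$, the sum on $b$ is
\[ \sum_{b\bmod c,\ (b,c)=1}\e\Big(\frac{(n_1-n_2)\bar b-hb}c\Big)\,\e\Big(\frac{-n_1t\bar b^2}d\Big). \]
Expanding the last factor in additive characters of $\bar b\bmod d$ gives $d$ Kloosterman sums, each $O_h(c^{1/2+\epsilon})$. The integral with $I(u)$ inserted is thus $\ll dx^{6/5+\epsilon}C^{-1/2}=dx^{0.9+\epsilon}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Choosing the tuple}
A \emph{frame} consists of even integers $0\le h_1<\dots<h_k$, with $k\ge2$, and a residue class $\nu\bmod W$, such that
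\begin{enumerate}
\item[(i)] $W$ is $8$ times an odd squarefree number, and every prime up to $h_k-h_1+1$ divides $W$;
\item[(ii)] each $\nu+h_i$ is coprime to $W$;
\item[(iii)] $(\nu+h,W)>1$ for every other integer $h\in[h_1,h_k]$.
\end{enumerate}
Let $E_i$ be the odd part of $(\nu+h_i-1,W)$. By (iii), the primes among the $n+h_i$ are consecutive whenever $n\equiv\nu\pmod W$ is large.

Condition (iii) can always be arranged last, as in \cite{BFTB,pollack}. For each even $h\in[h_1,h_k]$ outside the tuple, multiply $W$ by a new large prime $q$ and require $\nu\equiv-h\pmod q$. Since $h_i-h$ is neither $0$ nor $1$, this preserves (ii) and the $E_i$.

\begin{lem}\label{lem:frame}
Let $k\ge2$, and let $D$ be the discriminant of a quadratic field. There is a frame with $D\mid W$, with $E_i=1$ and $\leg D{\nu+h_i}=-1$ for all $i$, and with $h_k-h_1\le B_k$. Here $B_k$ is independent of $D$, and
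\[ B_2=30,\qquad B_{50}=6720,\qquad B_k\ll k(\log k)^2. \]
\end{lem}

\begin{proof}
We start with the $3L+1$ integers $h\in[0,30L]$ that are $\equiv0,6,12\pmod{30}$. We choose $\nu$ one prime at a time, discarding some $h$ as we go. Let $\ell$ be the largest prime dividing $D$.

First fix $\nu\bmod120$. If $\ell>5$, take $\nu\equiv17$ and keep every $h$. If $\ell\le5$, we keep at least $L+1$ values of $h$, all with $\leg D{\nu+h}=-1$, as follows. For even $D$, take $\nu\equiv17\pmod{30}$ and average over $\nu\bmod8$; this retains half of the $h$. For $D=-3$ or $5$, take $\nu\equiv17$ and keep the multiples of $30$. For $D=-15$, do the same with $\nu\equiv29$. In all cases $\nu+h\not\equiv0,1$ modulo $3$ and $5$.

Now run through the primes $7\le q\le\max\{\ell,30L+1\}$ in order. Suppose that $N$ values of $h$ remain. If $q\ne\ell$, discard those with $\nu+h\equiv0,1\pmod q$. By averaging, some choice of $\nu\bmod q$ leaves at least
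\begin{equation}\label{eq:rec} N-\lfloor2N/q\rfloor \end{equation}
of them. If $q=\ell$, we also demand $\leg D{\nu+h}=-1$. For each $h$ this prescribes $\leg{\nu+h}\ell$, so at least $(\ell-3)/2$ residues $\nu$ are acceptable. Some choice therefore leaves at least $N(\ell-3)/(2\ell)\ge2N/7$ values. It remains to see that $k$ values survive.

For general $k$, the primes up to $8k$ leave $\gg L/(\log k)^2$ values. Choose $L\ll k(\log k)^2$ so that $4k$ remain, and keep only these. No later prime other than $\ell$ removes anything, and $\ell$ leaves at least $k$.

For $k=2$, take $L=1$. If $\ell>7$, choose $\nu\equiv4\pmod7$, which keeps all of $0,6,12,30$. In every case no prime $q\ge7$ other than $\ell$ removes anything, and at least two values survive.

For $k=50$, take $L=224$. The expression \eqref{eq:rec} is nondecreasing in $N$. Iterating it from $225$ and from $673$ gives these counts after each prime:
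\[ \begin{array}{c|cccccccccccc}
q&\text{start}&7&11&13&17&19&23&29&31&37&41&43\\\hline
\text{A}&225&161&132&112&99&89&82&77&73&70&67&64\\
\text{B}&673&481&394&334&295&264&242&226&212&201&192&184\\[6pt]
q&47&53&59&61&67&71&73&79&83&89&97&>97\\\hline
\text{A}&62&60&58&57&56&55&54&53&52&51&50&50\\
\text{B}&177&171&166&161&157&153&149&146&143&140&138&\ge110
\end{array} \]
(Row B reaches $110$ at $q=211$ and is constant afterwards.) If $\ell\le5$, follow row A. Otherwise follow row B until reaching $\ell$. The entry of B preceding $\ell$, multiplied by $(\ell-3)/(2\ell)$, always exceeds the entry of A at $\ell$. So we may finish along row A.
\end{proof}

\subsection{The Maynard--Tao sieve with almost primes}
Fix a frame; implied constants may now depend on it. Put
\[ h_{k+i}=h_i-1\quad(1\le i\le k),\qquad P(n)=\prod_{j=1}^{2k}(n+h_j),\qquad V=\frac x{(\log x)^{2k}}. \]
A prime $q\nmid W$ exceeds $2k$, and $h_1,\dots,h_{2k}$ are distinct modulo $q$. In this subsection, sums involving the $n+h_j$ are restricted to $n\equiv\nu\pmod W$.

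For $0<\eta<\frac14$, let $\Ss$ be the set of such $n\in[x,2x]$ for which every prime factor $q\le x^\eta$ of $P(n)$ divides $W$. Suppose that $M\le x^{3/4}$ is $W$ times a squarefree number coprime to $W$. Brun's sieve \cite[Theorem 2.2]{HR} gives, uniformly in $M$ and $c$,
\begin{equation}\label{eq:brun}
\#\{n\in\Ss:n\equiv c\ (\mathrm{mod}\ M)\}\ll_\eta V\prod_{q\mid M/W}(q-2k)^{-1}.
\end{equation}
Let $\Ss_m$ be the set of $n\in\Ss$ for which at least $m$ of $n+h_1,\dots,n+h_k$ are prime.

\begin{prop}\label{prop:sieve}
There are absolute constants $k_0$ and $c_0<3.8075$ with the following property. Suppose that $(k,m)=(50,2)$ or that $k\ge\max\{k_0,e^{c_0m}\}$. Then for every frame there is an $\eta>0$ such that $\#\Ss_m\gg V$ for all large $x$.
\end{prop}

For large $k$ we rely on the following result, proved in \S\ref{sec:minorant}. Without the factor $8$, a minorant of this kind is what underlies Stadlmann's bound. The use of minorants here is due to Baker and Irving \cite{BI}.

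\begin{prop}\label{prop:minorant}
There are a constant $\kappa_0>1-3.6\cdot10^{-5}$ and a function $\varrho_0\le\Lambda$, supported on $[x,2x]$, such that $\varrho_0\ll\log x$, $\sum_n\varrho_0(n)\sim\kappa_0x$, and
\[ \sum_{d\in\Dd}\bigg|\sum_{n\equiv a\ (8d)}\varrho_0(n)-\frac1{\phi(8d)}\sum_n\varrho_0(n)\bigg|\ll_A\frac x{(\log x)^A} \]
for every $A$, uniformly for $a$ free of prime factors below $x^\delta$.
\end{prop}

We use the smooth weights of \cite{P8b}. For a smooth, compactly supported $F$ on $[0,\infty)$, let $S(F)$ be the supremum of its support. Write $e^uF(u)=\int\hat F(t)e^{-itu}\,dt$ with $\hat F$ rapidly decreasing, and put
\begin{equation}\label{eq:fourier}
\lambda_F(n)=\sum_{\substack{d\mid n\\(d,W)=1}}\mu(d)F\Big(\frac{\log d}{\log x}\Big)=\int\hat F(t)\prod_{q\mid n,\ q\nmid W}\big(1-q^{-(1+it)/\log x}\big)\,dt.
\end{equation}

\begin{lem}\label{lem:moments}
Fix $B\ge0$ and $F_1,\dots,F_{2k}$, and let $\lambda(n)=\prod_j\lambda_{F_j}(n+h_j)$. Uniformly in $\eta$,
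\[ \sum_{n\ge2}e^{-n/x}\lambda(n)^2\prod_{i\le k}\tau(n+h_i)^B\ll V\qquad\text{and}\qquad\sum_{n\in[x,2x]\setminus\Ss}\lambda(n)^2\ll\eta V. \]
\end{lem}

\begin{proof}
Put $T=1+\max_j|t_j|$ and $u_T(q)=\min\{1,T\log q/\log x\}$. By \eqref{eq:fourier} and Cauchy--Schwarz,
\[ \lambda(n)^2\ll\int\prod_j|\hat F_j(t_j)|\prod_{q\mid P(n),\ q\nmid W}4u_T(q)^2\,d\mathbf t. \]
Let $f_T$ be multiplicative, with $f_T(q^a)=4(a+1)^Bu_T(q)$ for $q\nmid W$ and $f_T(q^a)=1$ for $q\mid W$. The product on $q$, multiplied by the divisor functions, is at most $f_T(P(n))$. For $n\in[x,2x]\setminus\Ss$, it is at most $T\eta f_T(P(n))$.

Split $n$ into classes modulo a high fixed power of $W$, and divide each linear factor of $P$ by its content. This does not change $f_T(P(n))$. It leaves at most one root modulo each $q\mid W$, so Lemma \ref{lem:nair} applies. For $X\ge x$ it gives
\[ \sum_{2\le n\le X}f_T(P(n))\ll\frac X{(\log x)^{2k}}\Big(\frac{T\log X}{\log x}\Big)^{O(1)}. \]
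Both claims follow on summing dyadically and integrating.
\end{proof}

In the next lemma, $(\varrho,\theta,\kappa)$ is either $(\Lambda,\frac12,1)$ or $(\varrho_0,\theta_0,\kappa_0)$. In the second case we assume that all $S(F_j)$ and $S(G_j)$ are below $\delta$. Put
\[ \mathfrak S=\frac1W\Big(\frac W{\phi(W)}\Big)^{2k}\prod_{q\nmid W}\Big(1-\frac{2k}q\Big)\Big(1-\frac1q\Big)^{-2k}>0. \]

\begin{lem}\label{lem:asymp}
Write $\sigma_j=S(F_j)+S(G_j)$ and $I_j=\int_0^\infty F_j'G_j'$ for $j\le2k$, and let $i\le k$. Then
\begin{align*}
\sum_{x\le n\le2x}\prod_j(\lambda_{F_j}\lambda_{G_j})(n+h_j)&=\Big(\mathfrak S\prod_jI_j+o(1)\Big)V&&\text{if }\sum_j\sigma_j<1,\\
\sum_{x\le n\le2x}\frac{\varrho(n+h_i)}{\log3x}\prod_{j\ne i}(\lambda_{F_j}\lambda_{G_j})(n+h_j)&=\Big(\kappa\mathfrak S\prod_{j\ne i}I_j+o(1)\Big)V&&\text{if }\sum_{j\ne i}\sigma_j<\theta.
\end{align*}
\end{lem}

\begin{proof}
This is the computation of \cite[\S4]{P8b}, with $W$ fixed. Expand the divisor sums. Only terms with the $[d_j,d_j']$ pairwise coprime occur, and each puts $n$ in one class modulo $Wd$, where $d=\prod[d_j,d_j']$.

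In the first sum, replace the number of such $n$ by $x/(Wd)$. The total error is $O(x^{\sum\sigma_j})$. What remains is $x/W$ times the integral, against $\prod\hat F_j(t_j)\hat G_j(t_j')$, of
\[ \prod_{q\nmid W}\Big(1-\frac1q\sum_j\big(q^{-s_j}+q^{-s_j'}-q^{-s_j-s_j'}\big)\Big),\qquad s_j=\frac{1+it_j}{\log x},\quad s_j'=\frac{1+it_j'}{\log x}. \]
This product is $O((\log x)^{6k})$, so we may assume that all $|t_j|,|t_j'|\le\sqrt{\log x}$. Comparison with $\prod_j\zeta(1+s_j+s_j')/(\zeta(1+s_j)\zeta(1+s_j'))$ shows that it then equals $(W\mathfrak S+o(1))\prod_js_js_j'/(s_j+s_j')$. The first formula follows, since
\[ \iint\frac{(1+it)(1+it')}{2+it+it'}\hat F(t)\hat G(t')\,dt\,dt'=\int_0^\infty F'G'. \]

In the second sum, $n+h_i$ lies in a reduced class, and $\phi(Wd)$ replaces $Wd$. The same constant $\mathfrak S$ appears because $1-\frac{2k-1}{q-1}=(1-\frac{2k}q)(1-\frac1q)^{-1}$. For the error terms, choose an integer $a\equiv\nu+h_i\pmod W$ at random, taking $a\bmod q$ independently and uniformly from $\{h_i-h_j:j\ne i\}$ for each prime $q\le x$ not dividing $W$. Each class modulo $Wd$ that occurs is hit with probability at least $\tau(d)^{-O(1)}$. So the total error is $\ll\max_a\sum_d\tau(d)^{O(1)}|\mathcal E(Wd,a)|$, where $\mathcal E$ is the error for $\varrho$ in one progression. This is $o(V)$ by Cauchy--Schwarz, the trivial bound $\mathcal E\ll x\log x/\phi(d)$, and either the Bombieri--Vinogradov theorem or Proposition \ref{prop:minorant}.
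\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
For a function $f$ on $(0,\infty)^k$, write $f^{(i)}=\int f\,dt_i$. We first find square-integrable functions $f$, supported on $\sum t_j<A$, and $f_i$, supported on $\sum_{j\ne i}t_j<A'$, such that $A'\le A<\frac12$, $A+A'=\theta$, and
\[ \mathcal J:=\kappa\sum_{i=1}^k\big(2\langle f^{(i)},f_i\rangle-\|f_i\|^2\big)-(m-1)\|f\|^2>0. \]

For $(k,m)=(50,2)$, take $\theta=\frac12$, $A=0.26$, $A'=0.24$, and let $f_i$ be the restriction of $f^{(i)}$. Polymath's bound $M_{50,1/25}>4.0043$ \cite[Theorem 3.13]{P8b} says, after rescaling by $\frac14$, that some $f$ has $\sum_i\|f_i\|^2>\frac14(4.0043)\|f\|^2$. So $\mathcal J>0$.

For large $k$, take $\theta=\theta_0$, $A=A'=\theta_0/2$, and $f_i=f^{(i)}$. Following Maynard \cite{maynard}, fix a small $\epsilon>0$, let $u(t)=(1+t\log k)^{-1}$ on $[0,k^{1-\epsilon}]$ and $0$ elsewhere, and let $f=\prod_ju(kt_j/A)$ on $\sum t_j<A$. For large $k$, all $t_j<\delta$ on the support. As $k\to\infty$, we have $\int u\to1-\epsilon$ and $\int u^2\sim1/\log k$. The probability density proportional to $u^2$ has mean at most $1-\epsilon+o(1)$ and variance at most $k^{1-\epsilon}$. By Chebyshev's inequality, a sum of $k-1$ independent samples is below $k-k^{1-\epsilon}$ with probability $1-o(1)$. Hence
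\[ \sum_i\|f^{(i)}\|^2\ge\big((1-\epsilon)^2-o(1)\big)A(\log k)\|f\|^2. \]
Now $3.8075A=1.000039875$, so $3.8075A\kappa_0>1$. Thus $\mathcal J>0$ for suitable $\epsilon$, $k_0$ and $c_0<3.8075$.

By density, we may suppose that $f$ and the $f_i$ are finite sums of products $\prod_ju_j(t_j)$ of smooth functions, each product supported in a closed box inside the relevant open region. In the second case we keep $f_i=f^{(i)}$. To such a product attach $\prod_j\lambda_{F_j}(n+h_j)$, where $F_j(t)=\int_t^\infty u_j$. Define $\lambda[f]$, $\lambda[f^{(i)}]$ and $\lambda[f_i]$ by linearity. Choose $G$ with $\int G'^2=1$ and with $S(G)$ so small that Lemma \ref{lem:asymp} applies below, and put
\[ w(n)=\lambda[f]^2\prod_{j>k}\lambda_G(n+h_j)^2. \]
If $n+h_i$ is prime, then $\lambda[f]=\lambda[f^{(i)}]$. So in both cases, unless $n+h_i$ is a proper prime power,
\[ 1_{n+h_i\text{ prime}}\,\lambda[f]^2\ge\frac{\varrho(n+h_i)}{\log3x}\big(2\lambda[f^{(i)}]\lambda[f_i]-\lambda[f_i]^2\big). \]
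Proper prime powers contribute $O(x^{2/3})$. Lemma \ref{lem:asymp} now yields
\[ \sum_{x\le n\le2x}\big(\#\{i\le k:n+h_i\text{ prime}\}-(m-1)\big)w(n)\ge(\mathfrak S\mathcal J+o(1))V. \]
Thus the $n$ giving at least $m$ primes carry weight $\gg V$. By Lemma \ref{lem:moments}, the same is true of $\Ss_m$ once $\eta$ is small. Since $w(n)\ll_\eta1$ on $\Ss$, the proposition follows.
\end{proof}

\subsection{Deduction of Theorem \ref{thm:main}}
Take $k=50$ if $m=2$, and $k=\lceil\max\{k_0,e^{c_0m}\}\rceil$ otherwise. Put $C_m=B_k$, so that $C_m\ll m^2e^{c_0m}\ll e^{3.8075m}$. Use the frame of Lemma \ref{lem:frame}, with $D$ the discriminant of $\Q(\sqrt g)$, and take $\eta$ from Proposition \ref{prop:sieve}.

Suppose that $n\in\Ss$, that $p=n+h_i$ is prime with $i\le k$, and that $q$ obstructs $g$ at $p$. Since $\leg gp=-1$ and $E_i=1$, we have $q\nmid W$. Hence $q>x^\eta$. Fix a small $\epsilon>0$, and count these $n$ according to the size of $q$.
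\begin{enumerate}
\item If $q\le x^{1/2-\epsilon}$, Lemma \ref{lem:hooley} gives $O(x^{1-\eta}+x^{1-\epsilon}\log x)$ values.
\item If $x^{1/2-\epsilon}<q\le x^{1/2+\epsilon}$, we use only $q\mid n+h_i-1$. Then \eqref{eq:brun} with $M=Wq$ gives $O_\eta(V\sum1/q)=O_\eta(\epsilon V)$ values.
\item If $q>x^{1/2+\epsilon}$, Lemma \ref{lem:MS} with $t=1$ gives $O(x^{1-2\epsilon})$ values.
\end{enumerate}
For small $\epsilon$ and all large $x$, the total is less than $\#\Ss_m$. Any remaining $n\in\Ss_m$ supplies a run of the required kind. \qed

\subsection{Proof of Proposition \ref{prop:minorant}}\label{sec:minorant}
Let $\chi$ be a character modulo $8$; note that it is real. Let $\mu_0$ be the restriction of $\mu$ to $[1,(2x)^{1/10}]$. Consider nonnegative $t_1,\dots,t_j$ with sum $1$. Call them \emph{exceptional} if five of them are at least $0.19$ and each of these five is at most $\frac{31}{150}-t_0$, where $t_0$ is the sum of the rest. This forces $t_0\le\frac1{120}$.

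\begin{lem}\label{lem:types}
Let $j\le100$. For $i\le j$, let $\alpha_i$ be a smooth sequence at scale $x^{t_i}$, or $\mu_0$ times such a sequence. If $t_1,\dots,t_j$ are not exceptional, then $\chi\alpha_1*\dots*\chi\alpha_j$ is well distributed.
\end{lem}

We first check that one of the following holds:
\begin{enumerate}
\item[(I)] some $t_i\ge0.39$;
\item[(II)] some subsum of the $t_i$ lies in $[0.405,0.595]$;
\item[(III)] three of the $t_i$, each at least $0.19$, have sum at least $0.8925$.
\end{enumerate}
Suppose not, and order the $t_i$ decreasingly. Let $l\le5$ of them be at least $0.19$, and let $t_0$ be the sum of the rest. As (II) fails, a subsum below $0.405$ stays below $0.405$ when terms smaller than $0.19$ are added. As (I) fails too, $l\ge3$. As (III) fails, $t_2+t_3<0.595$, and so $t_0+t_2+t_3<0.405$. If $l\le4$, the total is below $0.405+0.39+0.2025<1$. So $l=5$. Then $t_0+t_1+t_2$ is at most $0.43$, and hence is below $0.405$. This gives $t_2\ge t_3>0.595/3$ and $t_0+t_1<\frac{31}{150}$, so the $t_i$ are exceptional.

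In cases (I) and (III), the distinguished factors are too long to involve $\mu_0$, so they are smooth. For these cases we restrict to $Q<d\le2Q$, and we write $X\lessapprox Y$ for $X\ll x^{O(\delta)}Y$. If $\psi$ is smooth at scale $N$, Poisson summation modulo $8d$ gives
\begin{equation}\label{eq:poisson}
\sum_{n\equiv u\ (d)}\chi(n)\psi(n)=\chi(d)\sum_{|h|\le x^\delta Q/N}G(h)\,\e\Big(\frac{\bar8hu}d\Big)\int\psi(dy)\,\e\Big(\frac{-hy}8\Big)\,\mathrm dy+O(x^{-100}),
\end{equation}
where $G(h)=\frac18\sum_{c\bmod8}\chi(c)\e(ch/8)$. The variable $y$ ranges over an interval of length $O(N/Q)$. We fix $y$, and we absorb powers of $8$ into $a$. Now $\Delta(f;d,a)$ is the sum over the class $a$ minus its average over $a$, and this average may be taken to a common modulus for all $d$. So terms independent of $a$ may be dropped, provided that we bound the others uniformly in $a$. We will also use that any $d\in\Dd$ with $d\ge R\ge1$ factors as $rs$ with $x^{-\delta}R<r\le R$.

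\subsubsection{Case (I)}
Here we have $\alpha*\chi\psi$, with $\psi$ smooth at scale $N\ge x^{0.39}$ and $\alpha$ an arbitrary sequence at scale $M=x/N$. Put $H=x^\delta Q/N$. The term $h=0$ may be dropped, so assume $H\ge1$. We must bound $(N/Q)T$, where
\[ T=\sum_d\bigg|\sum_{(n,d)=1}\ \sum_{0<|h|\le H}\alpha(n)\gamma(h)\,\e(ah\bar n/d)\bigg|,\qquad|\gamma|\le1. \]
Factor $d=rs$ with $R=x^{0.14}$, and apply Cauchy--Schwarz in $s$ and $n$. This leaves sums on $n$ indexed by $s,r_1,r_2,h_1,h_2$. Put $z=h_1r_2-h_2r_1$. There are $\lessapprox RH$ quadruples with $z=0$, and we bound their sums by $O(M)$. For $z\ne0$, \eqref{eq:weil} with modulus $s[r_1,r_2]$ gives $\lessapprox(QR)^{1/2}+M(z,s)/s$, and $(z,s)\lessapprox1$ on average over $s$. Hence
\[ \Big(\frac{NT}{Qx}\Big)^2\lessapprox H^2\Big(\frac1{RH}+\frac{(QR)^{1/2}}M+\frac RQ\Big)\lessapprox\frac Q{NR}+\frac{Q^{5/2}R^{1/2}}{Nx}+\frac{QR}{N^2}\ll x^{-0.004}. \]
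This suffices when $\delta$ is small.

\subsubsection{Case (II)}
Group the factors as $\chi\alpha*\chi\beta$, with $\beta$ at scale $N\in[x^{0.405},x^{1/2}]$. Theorem \ref{thm:typeII} need not apply directly, since $\chi\beta$ may be biased modulo $8$. Call a factor \emph{long} if $t_i>10^{-4}$. The Siegel--Walfisz condition needs checking only for $d\le(\log x)^B$, with $B$ arbitrary, since Cauchy--Schwarz handles larger $d$. For such $d$ it is enough to bound the sums against $\chi'1_{(\cdot,r)=1}$, for all characters $\chi'\bmod8d$. These sums factor over a convolution.

If $\beta$ has a long factor involving $\mu_0$, the Siegel--Walfisz theorem for $\mu$ shows that $\chi\beta$ is Siegel--Walfisz, and we are done. Otherwise all the long factors $\psi_i$ of $\beta$ are smooth. Replace them by dilates $\psi_i(c_in)$, where $\prod c_i=1$ and all but one of the new scales equal $x^{10^{-4}}$. Call the resulting convolution $\beta^\sharp$. It has a smooth factor of scale at least $x^{0.395}$, so $\chi\alpha*\chi\beta^\sharp$ is well distributed by case (I).

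For any smooth $\psi$, M\"obius inversion and partial summation give
\[ \sum_{(n,r)=1}\chi'(n)\psi(n)=c(\chi',r)\int\psi+O\big(\tau(r)(\log x)^{O_B(1)}\big), \]
where $|c(\chi',r)|\le1$ and $c(\chi',r)$ is independent of $\psi$. Our dilations preserve $\prod_i\int\psi_i$, so the main terms for $\beta$ and $\beta^\sharp$ agree. Therefore $\chi(\beta-\beta^\sharp)$ is Siegel--Walfisz, and Theorem \ref{thm:typeII} applies to the difference.

\subsubsection{Case (III)}
We adapt \cite[\S7]{P8a}. Let $N\ge x^{0.8925}$ be the product of the three scales, and let $\alpha$, at scale $M=x/N$, collect the other factors. Three applications of \eqref{eq:poisson} produce the factor $N/Q^3$ and the sums
\[ \sum_{u_1u_2u_3\equiv a\bar n\ (d)}\e\Big(\frac{h_1u_1+h_2u_2+h_3u_3}d\Big)=F_b(\mathbf h)\,d'K(a\bar n\bar b^3h_1h_2h_3;d'). \]
Here $b=(h_1h_2h_3,d)$ and $d=bd'$. The number $F_b(\mathbf h)$ is the product over $p\mid b$ of $1$, $1-p$ or $(p-1)^2$, according as $p$ divides one, two or three of the $h_i$.

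Terms with $h_1h_2h_3=0$ are independent of $a$. In the others write $h_1h_2h_3=bcl$, where $c=(h_1h_2h_3/b,b^2)$. Then $|F_b|\le c$ and $0<|l|\le H:=x^{3\delta}Q^3/(Nbc)$. Put $Q'=Q/b$. A given pair $b,c$ contributes
\begin{equation}\label{eq:bc}
\lessapprox\frac{Q^2M}{b^3}\cdot\frac T{Q'MH},\qquad T=\sum_{d'\asymp Q'}\bigg|\sum_{(n,bd')=1}\ \sum_{0<|l|\le H}\alpha(n)\gamma(l)K(a'l\bar n;d')\bigg|,
\end{equation}
where $bd'\in\Dd$, $\gamma\lessapprox1$, $(a',d')=1$, and neither $\gamma$ nor $a'$ depends on $d'$. There are $\lessapprox1$ values of $c$ for each $b$. The trivial bound $T\lessapprox Q'MH$ shows that the ranges $Q\le x^{0.4}$ and $b>x^{0.1}$ contribute $\lessapprox x^{0.96}$.

In the remaining range, factor $d'=rs$ with $R=x^{0.2089}$, and apply Cauchy--Schwarz in $s$ and $l$. We meet the sums
\[ \sum_{|l|\le H}K(a'l\bar n_1;r_1s)\overline{K(a'l\bar n_2;r_2s)}. \]
Put $z=n_1r_1^3-n_2r_2^3$. There are $\lessapprox RM$ quadruples with $z=0$, and their sums are $\lessapprox H$. Otherwise, complete the sum modulo $s[r_1,r_2]$ and use \eqref{eq:deligne}. At a prime $p\mid s$, the two parameters $u,u'$ agree exactly when $p\mid z$. The nonzero and zero frequencies give, respectively,
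\[ \lessapprox(sr_1r_2)^{1/2}\qquad\text{and}\qquad\lessapprox H\,(z,s)^{1/2}(r_1,r_2)\,(sr_1r_2)^{-1/2}. \]
The greatest common divisors are $\lessapprox1$ on average. Since $c\le b^2$, we find that
\[ \Big(\frac T{Q'MH}\Big)^2\lessapprox\frac1{RM}+\frac{(Q'R)^{1/2}}H+\frac1{(Q'R)^{1/2}}\le b^{5/2}\Big(\frac1{RM}+\frac{NR^{1/2}}{Q^{5/2}}+\frac1{(QR)^{1/2}}\Big). \]
As $\sum b^{-7/4}$ converges, the sum of \eqref{eq:bc} is
\[ \lessapprox x\Big(\frac{Q^4}{RNx}+\frac{Q^{3/2}R^{1/2}}N+\frac{Q^{7/2}}{N^2R^{1/2}}\Big)^{1/2}\ll x\big(x^{-0.0002}+x^{-0.0001}+x^{-0.05}\big)^{1/2}. \]
This proves Lemma \ref{lem:types}.

\subsubsection{The minorant}
Fix a smooth function $0\le\psi\le1$ supported on $[0.17,0.2068]$ and equal to $1$ on $[0.18,0.2067]$. Put
\[ \Lambda_0(n)=\psi\Big(\frac{\log n}{\log x}\Big)\frac{\Lambda(n)}{\log n},\qquad\varrho_0(n)=\Lambda(n)-\frac{\log n}5\,\Lambda_0^{*5}(n)\quad(x\le n\le2x). \]
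Clearly $\varrho_0\le\Lambda$. Also $\varrho_0\ll\log x$, since $\sum_{d\mid n}\Lambda_0(d)\ll1$. By the prime number theorem, $\sum\varrho_0(n)\sim\kappa_0x$, where
\[ 1-\kappa_0=\frac15\int_{t_1+\dots+t_5=1}\prod_{i=1}^5\frac{\psi(t_i)}{t_i}\,dt_1\cdots dt_4\le\frac15\cdot\frac{0.034^4}{24}\cdot3200<3.6\cdot10^{-5}. \]
Here we integrated over the simplex $t_i\le0.2068$ and bounded the convex function $1/\prod t_i$ by its value at a vertex.

For nonprincipal $\chi$, the prime number theorem modulo $8$ gives $\sum\chi(n)\varrho_0(n)\ll_Ax(\log x)^{-A}$. The $n$ with a prime factor below $x^\delta$ contribute $O(x^{0.92})$ to $\sum|\varrho_0(n)|$. It therefore remains only to show that each $\chi\varrho_0$ is well distributed.

On $[1,2x]$ we have Heath-Brown's identity
\[ \Lambda=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}j\,\mu_0^{*j}*1^{*(j-1)}*\log. \]
Insert it into $\Lambda$ and into each of the five factors $\Lambda_0$. This writes $\varrho_0(n)/\log x$ as a finite combination of sums
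\begin{equation}\label{eq:general}
\sum_{n=n_1\cdots n_j}\epsilon_1(n_1)\cdots\epsilon_j(n_j)\,\Psi(t_1,\dots,t_j),\qquad t_i=\frac{\log n_i}{\log x},
\end{equation}
with $j\le100$, each $\epsilon_i\in\{1,\mu_0\}$, and $\Psi$ a fixed smooth function, which we may take compactly supported.

If $\Psi$ vanishes near all exceptional points, then $\chi$ times \eqref{eq:general}, restricted to $[x,2x]$, is well distributed. To see this, smoothly partition each variable into ranges of ratio $1+(\log x)^{-B}$. For large $B$, this removes the condition $x\le n\le2x$ with an acceptable error, as in \cite[\S3]{P8a}. Discard the boxes on which $\Psi=0$. Separate the variables by Fourier inversion of $\Psi$, truncating the frequencies at $\log x$, and take real and imaginary parts. Lemma \ref{lem:types} applies to each resulting convolution.

Now fix a smooth $\Phi(t_0;t_1,\dots,t_5)$, symmetric in the last five variables, that equals $1$ near the exceptional values and is supported where
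\[ t_0<0.01,\qquad t_i>0.18,\qquad t_0+t_i<0.2067\qquad(1\le i\le5). \]
For a set $S$ of five variables in \eqref{eq:general}, put $\Phi_S=\Phi(\sum_{i\notin S}t_i;(t_i)_{i\in S})$. Then $\Psi\cdot(1-\sum_S\Phi_S)$ vanishes near the exceptional points. We finish by showing that the parts weighted by $\sum_S\Phi_S$ cancel exactly.

In these parts, the variables in $S$ do not carry $\mu_0$. The others have product below $x^{0.01}$, so that $\mu_0=\mu$ on them. We use the identities
\[ \sum_{j=1}^{10}(-1)^{j-1}\binom{10}j\binom{j-1}l=(-1)^l\quad(0\le l\le9),\qquad\mu^{*l}\cdot\log=-l\,\mu^{*l}*\Lambda. \]
In Heath-Brown's identity, mark $l\le5$ variables $n_1,\dots,n_l$ not carrying $\mu_0$, in all possible ways, and let $n_0<x^{0.01}$ be the product of the rest. Separate the cases where the logarithmic variable is marked or not, and symmetrize. The total coefficient is
\[ \frac{(-1)^{l-1}}l\mu^{*l}(n_0)\log(n_1\cdots n_l)+(-1)^l(\mu^{*l}*\Lambda)(n_0)=\frac{(-1)^{l-1}}l\mu^{*l}(n_0)\log(n_0n_1\cdots n_l). \]
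Taking $l=5$, we see that the part coming from $\Lambda(n)$ is
\begin{equation}\label{eq:bad}
\frac{\log n}5\sum_{n=n_0n_1\cdots n_5}\mu^{*5}(n_0)\,\Phi(t_0;t_1,\dots,t_5).
\end{equation}
In the part coming from $\Lambda_0^{*5}$, each of the five factors must contain exactly one variable of $S$, and then its weight $\psi$ equals $1$. By the case $l=1$, after division by the logarithm, each factor contributes $\mu$ of the product of its unmarked variables. So the part coming from $\frac15(\log n)\Lambda_0^{*5}(n)$ is also \eqref{eq:bad}. \qed

\section{Proof of Theorem \ref{thm:246}}

\subsection{The frame}
For $m\ge3$, take $k$ as before and any frame from Lemma \ref{lem:frame}, so that all $E_i=1$. For $m=2$, take the $50$-tuple used in \cite{P8b}:
\begin{gather*}
0,4,6,16,30,34,36,46,48,58,60,64,70,78,84,88,90,94,100,106,\\
108,114,118,126,130,136,144,148,150,156,160,168,174,178,184,\\
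190,196,198,204,210,214,216,220,226,228,234,238,240,244,246.
\end{gather*}
Take $\nu$ odd, with $\nu\equiv-a_q\pmod q$ for odd $q<100$, where $a_q$ is a class missed by the tuple. Then $q\mid E_i$ exactly when $h_i\equiv a_q+1\pmod q$. We choose $a_3=2$ and the following values.
{\small\[ \begin{array}{cc|l||cc|l}
q&a_q&h_i\equiv a_q+1&q&a_q&h_i\equiv a_q+1\\\hline
5&2&48,58,78,88,108,118,148,168,178,198,228,238&23&5&6,144,190\\
7&5&6,34,48,90,118,160,174,216,244&29&9&126,184\\
11&10&0,88,198,220&31&14&46,108\\
13&11&64,90,168,220,246&37&1&150\\
17&1&36,70,240&41&1&84\\
19&9&48,238&53&13&226
\end{array} \]}%
For $q=43,47,59,61,67,71,73,79,83,89,97$, take $a_q=9,44,14,10,7,9,12,12,9,2,7$, respectively; then the tuple misses $a_q+1$ too. For $100<q\le247$, choose $\nu$ outside the $100$ or fewer roots of $P$. Finally, arrange condition (iii).

Put $\rho_i=\prod_{q\mid E_i,\ q>3}(1-1/q)$. The table shows that $\rho_i=\frac{432}{665}$ for $h_i=48$, that $\rho_i=\frac{24}{35}$ for $h_i=118$, and that $\rho_i\ge\frac8{11}$ otherwise. Thus
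\begin{equation}\label{eq:rho}
\rho_i+\rho_{i'}\ge\tfrac{888}{665}>\tfrac43\qquad(i\ne i').
\end{equation}

Fix $\eta$ as in Proposition \ref{prop:sieve}, and suppose that the theorem is false. Then its conclusion fails for integers $g_1,g_2,\dots$, where $g_j$ is exactly divisible by a prime $\ell_j\nmid Wg_1\cdots g_{j-1}$ and all $\ell_j$ are large in terms of $k$. The $g_j$ are multiplicatively independent.

We fix a large $r$ and let $x\to\infty$. We will find $n\in\Ss_m$ and $j\le r$ such that $g_j$ is a primitive root for the first $m$ primes among the $n+h_i$. One $j$ then works for arbitrarily large $x$, which is a contradiction. Below, implied constants are independent of $r$ and the $g_j$, but the terms $o(V)$ may depend on them.

\subsection{The prime $2$}
Let $D_j$ be the discriminant of $\Q(\sqrt{g_j})$, and let $M=\mathrm{lcm}[W,D_1,\dots,D_r]$. The set
\[ J(n)=\Big\{j\le r:\leg{D_j}{n+h_i}=-1\text{ for all }i\le k\Big\} \]
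depends only on $n\bmod M$. Choose a class $n\bmod M$ uniformly at random, subject to $n\equiv\nu\pmod W$ and $(P(n),M/W)=1$. Condition on its residues modulo all primes dividing $D_1\cdots D_j$ except $\ell_j$. These determine $J(n)\cap[1,j-1]$.

The event $j\in J(n)$ then prescribes the $k$ symbols $\leg{n+h_i}{\ell_j}$. By Weil's bound, at least $2^{-k}\ell_j-O_k(\sqrt{\ell_j})$ residues qualify; see \cite[Lemma 2.2]{pollack}. So its conditional probability is at least $2^{-k-1}$. Comparing with a binomial distribution, we see that
\begin{equation}\label{eq:J} \#J(n)\ge2^{-k-2}r \end{equation}
with probability $1-O(1/r)$. By \eqref{eq:brun}, inequality \eqref{eq:J} holds for all but $O(V/r)$ elements of $\Ss$.

\subsection{Large primes}
Here we argue as in \cite{GM,BP}. Let $t=\lceil2/\eta\rceil$. By Lemma \ref{lem:MS}, there are only $o(V)$ primes modulo which some $t$ of $g_1,\dots,g_r$ generate a group of order at most $3x^{1-\eta}$. Discard the $n$ for which some $n+h_i$ is such a prime. If $p=n+h_i$ is any other prime, at most $t$ primes $q>x^\eta$ divide $p-1$, and each obstructs fewer than $t$ of the $g_j$. So for each remaining $n$, primes $q>x^\eta$ rule out at most $kt^2$ indices $j$.

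For $j\in J(n)$, the only other possible obstructions at $n+h_i$ divide $E_i$. When $m\ge3$ there are none, and \eqref{eq:J} finishes the proof once $r$ is large.

\subsection{Small odd primes}
Now let $m=2$. For odd $v\mid W$, let $\xi_j=\leg{g_j}{\cdot}_v$ be the $v$th power residue symbol of $\Q(\zeta_v)$. We view $\xi_1,\dots,\xi_r$ as ray class characters modulo a common power of $vg_1\cdots g_r$. For $p\equiv1\pmod v$, put $R_v(j,p)=\sum_{\Nm\fa=p}\xi_j(\fa)$. For large $p$, this is the Ramanujan sum modulo $v$ at a discrete logarithm of $g_j$. So if $E\mid(W,p-1)$ is odd, then
\begin{equation}\label{eq:indicator}
\frac{\phi(E)}E\sum_{v\mid E}\frac{\mu(v)}{\phi(v)}R_v(j,p)
\end{equation}
is $1$ when no prime factor of $E$ obstructs $g_j$ at $p$, and is $0$ otherwise.

\begin{lem}\label{lem:meansquare}
Fix $i<i'\le k$, and let $n$ run over the elements of $\Ss$ for which $p=n+h_i$ and $p'=n+h_{i'}$ are prime. Let $Y_j(n)$ be one of
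\begin{gather*}
R_v(j,p)\quad(1<v\mid E_i),\qquad R_v(j,p')\quad(1<v\mid E_{i'}),\\
R_3(j,p)R_3(j,p')\quad(3\mid E_i,\ 3\mid E_{i'}).
\end{gather*}
Then $\sum_n\big|\sum_{j\in J(n)}Y_j(n)\big|^2\ll rV$ for large $x$.
\end{lem}

\begin{proof}
Fix $F$ with $F(0)=1$ and $S(F)=\eta'$, where $\eta'\le\eta$ is small in terms of the frame. Then $\lambda(n)=\prod_{l\le2k}\lambda_F(n+h_l)$ equals $1$ on $\Ss$. By Cauchy--Schwarz and positivity, the first of our sums is
\[ \ll\sum_{n\ge2,\ n\equiv\nu\ (W)}e^{-n/x}\lambda(n)^2\sum_{\Nm\fa=n+h_i}\bigg|\sum_{j\in J(n)}\xi_j(\fa)\bigg|^2. \]
The second is similar. For the third, we also sum over $\Nm\fa'=n+h_{i'}$ and replace $\xi_j(\fa)$ by $\xi_j(\fa)\xi_j(\fa')$. Expand the square. At most $\tau(n)^{\phi(v)}$ ideals have norm $n$, so the diagonal terms contribute $O(rV)$ by Lemma \ref{lem:moments}.

For $j\ne j'$, put $\xi=\xi_j\overline{\xi_{j'}}$. This character has odd order. It is nontrivial, because $g_j/g_{j'}$ has valuation $\pm1$ at the primes above $\ell_{\max\{j,j'\}}$. Since the $g_j$ are rational, $\xi(\bar\fa)=\overline{\xi(\fa)}$. It follows that $a_\xi$ is real. It also follows that $\xi$ does not factor through the norm, as it would then be real and of odd order. So Lemma \ref{lem:hecke} applies.

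Expand $\lambda(n)^2$, and split $n$ into classes modulo $M$ to fix $J(n)$. For large $x$, we obtain at most $x^{5k\eta'}$ sums of the shape in Lemma \ref{lem:hecke}, up to boundedly many initial terms. They have bounded coefficients and moduli at most $x^{5k\eta'}$. The exponents in that lemma do not depend on $\xi$, so the off-diagonal terms contribute $o(V)$ for our choice of $\eta'$.
\end{proof}

Discarding $O(V/\sqrt r)$ further elements of $\Ss$, we may assume that all the inner sums in Lemma \ref{lem:meansquare} have size at most $r^{3/4}$. For large $r$, some $n\in\Ss_2$ survives all our deletions. Let $p=n+h_i$ and $p'=n+h_{i'}$ be its first two primes.

Let $Z_j$ and $U_j$ be the indicators \eqref{eq:indicator} for $p$, with $E=E_i$ and $E=(E_i,3)$ respectively. Define $Z_j',U_j'$ likewise for $p'$. Since $Z_j\le U_j$ and $Z_j'\le U_j'$,
\[ Z_jZ_j'\ge U_jU_j'-(U_j-Z_j)-(U_j'-Z_j'). \]
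By \eqref{eq:indicator}, the right side is a constant plus a bounded combination of the quantities $Y_j(n)$. Let $u,u'\in\{\frac23,1\}$ be the constant terms of $U_j,U_j'$. The constant is
\[ uu'-u(1-\rho_i)-u'(1-\rho_{i'})\ge\max\{u,u'\}\big(\rho_i+\rho_{i'}-\tfrac43\big), \]
which is positive by \eqref{eq:rho}. Together with \eqref{eq:J}, this gives $\sum_{j\in J(n)}Z_jZ_j'\gg r$ for large $r$. In particular, the sum exceeds $kt^2$. Hence some $g_j$ is obstructed at neither $p$ nor $p'$. \qed

\section{Concluding remarks}

How small can a constant valid for every $g$ be? Let $C_m^*$ be the supremum, over nonsquare $g\ne-1$, of the left side of \eqref{eq:goal}. For the sequence of all primes one expects the values $2$ when $m=2$ and $O(m\log m)$ in general. Both are false for $C_m^*$. Recall Dickson's conjecture: integer linear polynomials with positive leading coefficients, whose product has no fixed prime divisor, are simultaneously prime infinitely often.

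\begin{thm}\label{thm:optimal}
We have $C_2^*\ge30$ and $C_m^*\gg m(\log m)^2$. If Dickson's conjecture holds, then $C_2^*=30$ and $C_m^*\asymp m(\log m)^2$.
\end{thm}

\begin{proof}
Suppose that $g=(-15)^{15}$ is a primitive root modulo $p>5$. Then $p\not\equiv1$ modulo $3$ or $5$, and $\leg p3\leg p5=\leg gp=-1$. This forces $p\equiv29\pmod{30}$, so $C_2^*\ge30$.

Next take $g=2^h$, where $h$ is the product of the odd primes up to $\sqrt m$. Large primes with primitive root $g$ avoid the classes $0$ and $1$ modulo each $q\mid h$. By the large sieve, an interval of length $H$ contains $O((H+m)/(\log m)^2)$ of them. Hence $C_m^*\gg m(\log m)^2$.

For the upper bounds, apply Lemma \ref{lem:frame} with $k=m$ and $D$ the discriminant of $\Q(\sqrt g)$. Take $\nu>1$, let $2^{a_i}\,\|\,\nu+h_i-1$, and put $W'=2^{\max a_i}W$. The product of the $2m$ polynomials
\[ W'T+\nu+h_i,\qquad(W'T+\nu+h_i-1)/2^{a_i} \]
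has no fixed prime divisor. Suppose that all take large prime values. Modulo $p=W'T+\nu+h_i$, the nonresidue $g$ has order $2^{a_i}$ or $p-1$, and the former is impossible for large $p$. Thus $C_m^*\le B_m$.
\end{proof}

On GRH we therefore have
\[ 30\le C_2^*\le6720\qquad\text{and}\qquad m(\log m)^2\ll C_m^*\ll e^{3.8075m}. \]
We have not closed either gap. Any smaller exponent would also improve the published bound for all primes. The number $6720$ comes from plain averaging, and a computer search should lower it. Our proof gives no value for $P_m$. Finally, recent preprints lower $246$ for the sequence of all primes; see \cite{stadlmann26} and the account in \cite{lewulis}. To use them here one would need Proposition \ref{prop:sieve} for their sieves and \eqref{eq:rho} for their tuples, and we have not established either.

\end{document}
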